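\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{No phase coexistence for the random-cluster model with $1\le q\le 2$, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the random-cluster model on $\Z^d$, $d\ge2$, with a real cluster weight $q\in[1,2]$. We prove that the free and wired measures coincide at the critical point, so that there is no latent heat, and that the susceptibility and the correlation length diverge. When $d$ is large, we also prove that there is no infinite cluster at criticality and that the susceptibility exponent equals $1$. For $d\ge3$, such results were available only for Bernoulli percolation and the Ising model. The proofs rest on an expansion of connection probabilities whose coefficients are non-negative for $q\in[1,2]$. It also gives the Simon--Lieb inequality for these values of $q$, on every graph.
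\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

The \textit{random-cluster model} with parameters $p\in[0,1]$ and $q\ge1$ on a finite graph $G=(V,E)$ is the probability measure on $\{0,1\}^E$ given by
\[
\phi_G[\omega]\ \propto\ q^{k(\omega)}\prod_{e\in E}p^{\omega_e}(1-p)^{1-\omega_e}.
\]
An edge $e$ is \textit{open} if $\omega_e=1$ and \textit{closed} otherwise, and $k(\omega)$ is the number of clusters, i.e.\ of connected components of the open subgraph. The case $q=1$ is Bernoulli percolation and the case $q=2$ is the graphical representation of the Ising model. We write $\calC_x$ for the cluster of $x$, $x\lr y$ if $y\in\calC_x$, and $\tau_G(x,y)=\phi_G[x\lr y]$.

Let $\G$ be an infinite, connected, locally finite and transitive graph with a fixed vertex $o$. Given a finite set of vertices $\Lambda$, we let $\phi^0_\Lambda$ be the measure on the subgraph induced by $\Lambda$. We let $\phi^1_\Lambda$ be the measure obtained after identifying all the vertices of $\partial\Lambda$, the set of vertices of $\Lambda$ with a neighbour outside $\Lambda$. As $\Lambda$ increases to $\G$, these measures converge to the \textit{free} and \textit{wired} measures $\phi^0_p$ and $\phi^1_p$. Let
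\[
p_c=\inf\big\{p:\phi^1_p[|\calC_o|=+\infty]>0\big\},\qquad \chi(p)=\sum_x\phi^0_p[o\lr x].
\]
On $\Z^d$ with $d\ge2$ we have $0<p_c<1$, and the \textit{correlation length} is defined by $\xi(p)^{-1}=-\lim_n\frac1n\log\phi^0_p[0\lr ne_1]$. Our main result is the following.

\begin{theorem}\label{thm:main}
Consider the model on $\Z^d$, with $d\ge2$ and $q\in[1,2]$.
\begin{enumerate}
\item[(i)] We have $\phi^0_{p_c}=\phi^1_{p_c}$. More generally, $\phi^0_p=\phi^1_p$ for every $p$.
\item[(ii)] There exists $c>0$ such that $\chi(p)\ge c/(p_c-p)$ for every $p<p_c$. Moreover, $\xi(p)\to+\infty$ as $p\uparrow p_c$.
\end{enumerate}
\end{theorem}

Item (i) is equivalent to the differentiability of the free energy in $p$ \cite[Chapter~4]{Gri06}. In high dimensions, we also prove that the percolation probability has no jump.

\begin{theorem}\label{thm:high}
There exists $d_0$ such that, for every $d\ge d_0$ and $q\in[1,2]$, the model on $\Z^d$ satisfies
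\[
\phi^1_{p_c}\big[|\calC_0|=+\infty\big]=0,
\]
and there exists $C>0$ such that $\chi(p)\le C/(p_c-p)$ for every $p<p_c$.
\end{theorem}

A central conjecture about the model is that the transition is of second order when $q$ is below some value $Q(d)\ge 2$ and of first order above it, with $Q(d)=2$ in high dimensions; see \cite{Gri06}. In the plane, $Q(2)=4$ by \cite{DST17,DGHMT21}. The transition is known to be of first order for large $q$ \cite{KS82,LMMRS91}, and for each integer $q\ge3$ when $d$ is large \cite{BC03}.

In the other direction and for $d\ge3$, the results we know of concern two values of $q$. For $q=2$, continuity was proven by Aizenman, Duminil-Copin and Sidoravicius \cite{ADS15} by using random currents; see also \cite{Bod06,Rao20} for uniqueness at every $p$. For $q=1$, Theorem~\ref{thm:main}(i) is trivial, the bound on $\chi$ is due to Aizenman and Newman \cite{AN84}, and Theorem~\ref{thm:high} follows from the work of Hara and Slade \cite{HS90}. The absence of critical Bernoulli percolation in all dimensions was reduced to a finite-graph inequality in \cite{KN24} and has recently been announced, see e.g.\ \cite{OAI26}. To our knowledge, no part of Theorems~\ref{thm:main} and~\ref{thm:high} concerning the critical point was known for any $q\in(1,2)$ and $d\ge3$. We stress that we do \emph{not} prove the absence of a critical infinite cluster when $3\le d<d_0$.

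\medskip

For non-integer $q$, one has neither the BK inequality nor the switching lemma. Our starting point is Vanneuville's proof of sharpness for Bernoulli percolation \cite{Van25}, which uses only an edge-by-edge exploration, a ghost field and stochastic domination, and which was motivated by dependent models. With the same three tools, we prove the following inequality. Here and below, finite graphs may have multiple edges (but no loops), each edge has its own parameter $p_e\in[0,1]$, and
\[
t_e=\frac{p_e}{p_e+q(1-p_e)}.
\]
For $F\subseteq E$, we let $G-F$ be the graph obtained by deleting the edges of $F$, and we let $\vec F$ be the set of these edges taken with both orientations.

\begin{theorem}[Simon--Lieb inequality]\label{thm:SL}
Let $q\in[1,2]$. For every finite graph $G=(V,E)$, every $F\subseteq E$ and all $x,b\in V$,
\[
\tau_G(x,b)\le\tau_{G-F}(x,b)+\sum_{e=(u,v)\in\vec F}\tau_{G-F}(x,u)\,t_e\,\tau_G(v,b).
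\]
\end{theorem}

For $q=2$, this goes back to Simon and Lieb \cite{Sim80,Lie80}, and for $q=1$ it follows from the BK inequality; see \cite[Chapter~9]{Gri06} for the question of other values of $q$. The inequality is false for every $q>2$. Indeed, if $G$ consists of two parallel edges and $F=E$, the left side is $(2t+(q-2)t^2)/(1+(q-1)t^2)$, which exceeds $2t$ for small $t$.

It is convenient to write $p=1-e^{-q\beta}$. As far as connections are concerned, two parallel edges with parameters $\beta_1,\beta_2$ are then equivalent to one edge with parameter $\beta_1+\beta_2$. Moreover, $dt/d\beta=(1-t)(1+(q-1)t)\le1$, so $t\le\beta$. By doubling every edge and applying Theorem~\ref{thm:SL} to the set of new edges, we obtain on every finite graph
\begin{equation}\label{eq:sprinkle}
\forall\beta\le\beta',\quad\tau_{\beta'}(x,y)\le\tau_\beta(x,y)+(\beta'-\beta)\sum_{(u,v)\in\vec E}\tau_\beta(x,u)\tau_{\beta'}(v,y).
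\end{equation}
This has the following consequence, whose first assertion fails on regular trees of degree at least $3$ when $q>2$ \cite{Hag96}.

\begin{theorem}\label{thm:trans}
Let $q\in[1,2]$ and let $\G$ be as above, with degree $D$. Then the free and wired measures have the same critical point. If $\beta_c$ corresponds to $p_c$, then $\chi(\beta)\ge1/(D(\beta_c-\beta))$ for every $\beta<\beta_c$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:trans} and~\ref{thm:main}(ii) by using Theorem~\ref{thm:SL}]
Let $\beta_c^0\ge\beta_c$ be the critical point of the free measure. By \cite{Hut20} (see also \cite{DRT19} for $\Z^d$), $|\calC_o|$ has an exponential tail under $\phi^0$ when $\beta<\beta^0_c$, so $\chi(\beta)<+\infty$. Identifying the vertices of $\partial\Lambda$ amounts to joining each of them to a new vertex by an edge with $t=1$. Theorem~\ref{thm:SL} applied to these edges gives
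\[
\phi^1[|\calC_o|=+\infty]\le\phi^1_\Lambda[o\lr\partial\Lambda]\le\sum_{u\in\partial\Lambda}\phi^0[o\lr u].
\]
The right side goes to $0$ as $\Lambda\uparrow\G$ if $\chi(\beta)<+\infty$. Hence $\beta_c=\beta_c^0$.

Next, let $X=\max_x\sum_y\phi^0_{\Lambda,\beta'}[x\lr y]$. By \eqref{eq:sprinkle}, $X\le\chi(\beta)+(\beta'-\beta)D\chi(\beta)X$. If $(\beta'-\beta)D\chi(\beta)<1$, then $X$ is bounded uniformly in $\Lambda$, so $\chi(\beta')<+\infty$ and $\beta'\le\beta_c$. This gives the bound on $\chi$.

Finally, on $\Z^d$, the FKG inequality and the symmetries of the lattice give
\[
\phi^0_p[0\lr x]^2\le\phi^0_p\big[0\lr2\|x\|_\infty e_1\big]\le e^{-2\|x\|_\infty/\xi(p)}.
\]
Thus $\chi(p)\le C(1+\xi(p))^d$, and $\xi(p)$ diverges.
\end{proof}

\noindent\textbf{Organization of the rest of the paper:}
\begin{itemize}
\item Section~\ref{sec:ideas} gives an informal account of the arguments;
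\item Section~\ref{sec:gen} deals with general finite graphs and contains the proof of Theorem~\ref{thm:SL};
\item Theorem~\ref{thm:main}(i) is proven in Section~\ref{sec:unique} and Theorem~\ref{thm:high} in Section~\ref{sec:high};
\item Section~\ref{sec:persp} lists some questions that remain open.
\end{itemize}

\section{Some ideas behind the proofs}\label{sec:ideas}

Where does the condition $q\le2$ come from? The random-cluster model is Bernoulli percolation with a reward $q$ for each independent cycle. Suppose that we want $x$ to be connected to $b$ and that we open an edge $\{x,y\}$. In terms of the other edges, the weight of this event is
\begin{equation}\label{eq:identity}
q^{\one_{x\lr y}}\,\one_{x\lr b\text{ or }y\lr b}=\one_{x\lr b}+(q-1)\one_{y\lr b}+(2-q)\one_{y\lr b,\;y\nlr x}.
\end{equation}
(Both sides equal $q$, $1$ or $0$ according to whether two, one or none of $x,y$ are connected to $b$.) The right side describes three moves of a walker: it stays at $x$, or goes to $y$, or goes to $y$ after deleting the cluster of $x$. When $q\in[1,2]$, all the coefficients are non-negative. By iterating, we write a connection probability as a positive combination of probabilities that certain sets of edges are \emph{closed}. These probabilities decrease when the boundary is wired.

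Why does this exclude coexistence? If $\phi^1\ne\phi^0$, then closing a long path should be much more costly under $\phi^1$ than under $\phi^0$. If the ratio of the costs is superpolynomial in the diameter of the path, the expansion shows that $\phi^1$ does not percolate, which is absurd. The difficulty is that, under $\phi^1$, closing a few edges might bring the whole path into the free phase. To rule this out, we add a ghost field of bounded total intensity along the path. This changes probabilities only by a bounded factor. However, it forces the density of closed edges to be concentrated whatever the edge parameters, so this density cannot switch abruptly from one value to the other.

\section{A general expansion of connection probabilities}\label{sec:gen}

From now on, $q\in[1,2]$.

\paragraph{A. Removing one edge.} Let $G=(V,E)$ be a finite graph, and let $\ell(\omega)=k(\omega)+|\omega|-|V|$ be the number of independent cycles of $\omega$, where $|\omega|$ is the number of open edges. Then
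\[
\phi_G[\omega]=\frac1{Z_G}\,q^{\ell(\omega)}\prod_{e\in E}t_e^{\omega_e}(1-t_e)^{1-\omega_e},
\]
and this defines $Z_G$. For $S\subseteq V$, let $E(S)$ be the set of edges with at least one endpoint in $S$. We use the following standard facts \cite[Chapter~3]{Gri06}:
\begin{itemize}
\item $\phi_G$ satisfies the FKG inequality and is stochastically increasing in each $t_e$. We call the latter property \textit{monotonicity};
\item Conditionally on the edges of $F$ being closed, the other edges have law $\phi_{G-F}$. Conditionally on $\calC_x=S$, the edges outside $E(S)$ have law $\phi_{G-E(S)}$.
\end{itemize}

\begin{lemma}\label{lem:rec}
Let $e=\{x,y\}\in E$, $t=t_e$ and $H=G-e$. Then $Z_G/Z_H=1+(q-1)t\,\tau_H(x,y)$ and, for every $b\in V$,
\begin{equation}\label{eq:rec}
\frac{Z_G}{Z_H}\,\tau_G(x,b)=\tau_H(x,b)+(q-1)t\,\tau_H(y,b)+(2-q)t\,\phi_H\big[\one_{y\notin\calC_x}\tau_{H-E(\calC_x)}(y,b)\big].
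\end{equation}
\end{lemma}

\begin{proof}
Opening $e$ increases $\ell$ by $\one_{x\lr y}$. This gives the first formula, and shows that the left side of \eqref{eq:rec} equals
\[
\phi_H\big[(1-t)\one_{x\lr b}+t\,q^{\one_{x\lr y}}\one_{x\lr b\text{ or }y\lr b}\big].
\]
We apply \eqref{eq:identity} and condition on $\calC_x$ in the last term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SL}]
Let $\mu(u)=\one_{u=b}+\sum t_e\tau_G(v,b)$, where the sum is over the edges $e=(u,v)\in\vec F$ that start at $u$. For a subgraph $H$ of $G$ with vertex set $V$, let
\[
\Psi_H(x)=\sum_u\tau_{H-F}(x,u)\mu(u).
\]
We prove that $\tau_H(x,b)\le\Psi_H(x)$ for every $x$, by induction on the number of edges of $H$. The theorem is the case $H=G$.

Assume first that all the edges of $H$ at $x$ belong to $F$ (this covers the case where $H$ has no edge). For such an edge $e=\{x,y\}$, \eqref{eq:rec} and monotonicity give $\tau_H(x,b)\le\tau_{H-e}(x,b)+t_e\tau_G(y,b)$. By removing these edges one at a time, we get $\tau_H(x,b)\le\mu(x)=\Psi_H(x)$.

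Otherwise, let $e=\{x,y\}\notin F$ be an edge of $H$, and write $t=t_e$ and $H'=H-e$. By \eqref{eq:rec} and the induction hypothesis,
\[
\frac{Z_H}{Z_{H'}}\tau_H(x,b)\le\Psi_{H'}(x)+(q-1)t\,\Psi_{H'}(y)+(2-q)t\,\phi_{H'}\big[\one_{y\notin\calC_x}\Psi_{H'-E(\calC_x)}(y)\big].
\]
The function $S\mapsto\one_{y\notin S}\Psi_{H'-E(S)}(y)$ is non-increasing. So the right side can only increase if we replace $\phi_{H'}$ by the stochastically smaller measure $\phi_{H'-F}$. By \eqref{eq:rec}, applied in $H-F$ with each $u$ in place of $b$, it then becomes $\frac{Z_{H-F}}{Z_{H'-F}}\Psi_H(x)$. This concludes the proof, since $Z_{H-F}/Z_{H'-F}\le Z_H/Z_{H'}$ by the first formula of Lemma~\ref{lem:rec}.
\end{proof}

\paragraph{B. The expansion in a ghost field.} Assume that $t_e<1$ for every $e\in E$. Given $h\in[0,1]^V$, we add a vertex $\gh$ and join it to each $u\in V$ by an edge with parameter $t=h_u$. We denote the resulting measure and partition function by $\phi^h_G$ and $Z^h_G$, and we let
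\[
m^h(x)=\phi^h_G[x\lr\gh].
\]
On a set $\Lambda$, the fields $h=0$ and $h=\one_{\partial\Lambda}$ give $\phi^0_\Lambda$ and $\phi^1_\Lambda$. If $h\le h'$ and $F\subseteq F'\subseteq E$, monotonicity in $G-F$ implies that
\begin{equation}\label{eq:ratio}
\frac{\phi^{h'}_G[F'\text{ closed}]}{\phi^h_G[F'\text{ closed}]}\le\frac{\phi^{h'}_G[F\text{ closed}]}{\phi^h_G[F\text{ closed}]}\le1.
\end{equation}

The next lemma is the main tool of the paper. For $q=2$ it is a version of the backbone and random walk expansions of \cite{Aiz82,BFS82}, and for $q=1$ it describes a depth-first search.

\begin{lemma}\label{lem:K}
There exist numbers $K^h(x,u)\ge0$, defined for $x,u\in V$ and $h\in[0,1]^V$, such that:
\begin{enumerate}
\item[(a)] $m^h(x)=\sum_uK^h(x,u)h_u$;
\item[(b)] $K^h(x,u)$ is non-increasing in $h$;
\item[(c)] $K^h(x,u)\le\tau_G(x,u)\,\max_\gamma\dfrac{\phi^h_G[\gamma\text{ closed}]}{\phi_G[\gamma\text{ closed}]}$, where $\gamma$ ranges over the paths from $x$ to $u$ in $G$ (and $K^h(x,u)=0$ if there is none).
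\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be a subgraph of $G$ with vertex set $V$, and let $x\in S\subseteq V$. Since $\ell$ is additive over clusters,
\begin{equation}\label{eq:cluster}
Z^h_H\,\phi^h_H[\calC_x=S]=w_H(S)\,Z^h_{H-E(S)}\prod_{v\in S}(1-h_v).
\end{equation}
Here $w_H(S)\ge0$ is the total weight of the configurations of the edges of $H$ in $E(S)$ for which $S$ is a cluster; it does not depend on $h$. (In $H-E(S)$, the edges between $S$ and $\gh$ are pendant, so they contribute a factor $1$ to the partition function.)

For $b\in V\cup\{\gh\}$, let $N_H(x)=Z^h_H\,\phi^h_H[x\lr b]$. If $e=\{x,y\}$ is an edge of $H$ and $H'=H-e$, then \eqref{eq:rec} and \eqref{eq:cluster} give
\[
N_H(x)=N_{H'}(x)+(q-1)t_eN_{H'}(y)+(2-q)t_e\sum_{\substack{S\subseteq V\\ x\in S,\ y\notin S}}w_{H'}(S)\prod_{v\in S}(1-h_v)\,N_{H'-E(S)}(y),
\]
provided that $b=\gh$ or $h=0$. Indeed, in both cases the clusters $\calC_x$ that contain $\gh$ do not contribute to \eqref{eq:rec}.

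Fix an ordering of $E$. Starting from $N_G(x)$, we apply this identity repeatedly, always with the first remaining edge of $E$ at the current vertex. We stop when the current vertex $u$ is isolated in the current graph $G-F$. At that point, $N_{G-F}(u)$ equals $Z^h_{G-F}h_u$ if $b=\gh$, and $Z_{G-F}\one_{u=b}$ if $h=0$. We obtain coefficients $a(x,u,F,S)\ge0$, independent of $h$ and $b$, such that (a) holds with
\[
K^h(x,u)=\sum_{F\subseteq E,\ S\subseteq V}a(x,u,F,S)\,\frac{Z^h_{G-F}}{Z^h_G}\prod_{v\in S}(1-h_v),
\]
and such that $K^0(x,u)=\tau_G(x,u)$. Here $S$ is the union of the deleted clusters, which are disjoint. The current vertex only moves along deleted edges, so $a(x,u,F,S)=0$ unless $F$ contains a path from $x$ to $u$. Since
\begin{equation}\label{eq:closed}
\frac{Z^h_{G-F}}{Z^h_G}=\frac{\phi^h_G[F\text{ closed}]}{\prod_{e\in F}(1-t_e)},
\end{equation}
items (b) and (c) follow from \eqref{eq:ratio}.
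\end{proof}

\paragraph{C. Covariances of edges.}

\begin{lemma}\label{lem:cov}
Let $e\in E$, let $x$ be an endpoint of $e$, and let $\alpha=\phi^h_G[\calC_x=\{x\}]$.
\begin{enumerate}
\item[(a)] If $h'\ge h$, then $\alpha\big(\phi^{h'}_G[\omega_e]-\phi^h_G[\omega_e]\big)\le m^{h'}(x)-m^h(x)$.
\item[(b)] If $f=\{u,v\}\in E\setminus\{e\}$, then $\alpha\Cov_{\phi^h_G}(\omega_e,\omega_f)\le K^h(x,u)+K^h(x,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:cluster} and \eqref{eq:closed}, each term of the sum $1-m^h(x)=\sum_{S\subseteq V}\phi^h_G[\calC_x=S]$ is non-increasing in $h$. The term $S=\{x\}$ equals $(1-h_x)\phi^h_G[E(\{x\})\text{ closed}]$. By keeping only this term and using \eqref{eq:ratio}, we get
\[
m^{h'}(x)-m^h(x)\ge\alpha\Big(1-\frac{\phi^{h'}_G[e\text{ closed}]}{\phi^h_G[e\text{ closed}]}\Big),
\]
which implies (a).

For (b), let $h'$ be equal to $1$ at $u$ and $v$, and to $h$ elsewhere. Under $\phi^{h'}_G$, the state of $f$ is independent of the other edges. So, by FKG and monotonicity,
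\[
\Cov_{\phi^h_G}(\omega_e,\omega_f)\le\phi^h_G[\omega_e\mid\omega_f=1]-\phi^h_G[\omega_e]\le\phi^{h'}_G[\omega_e]-\phi^h_G[\omega_e].
\]
We conclude by (a), since $m^{h'}(x)-m^h(x)\le K^h(x,u)+K^h(x,v)$ by Lemma~\ref{lem:K}(a),(b).
\end{proof}

\section{Proof of Theorem \ref{thm:main}(i)}\label{sec:unique}

We work on $\Z^d$ with $p\in(0,1)$, and distances are measured in the sup norm. We use the following facts from \cite[Chapter~4]{Gri06}. On the edges of a box $\Lambda$, the measures are stochastically ordered as $\phi^0_\Lambda\preceq\phi^0\preceq\phi^1\preceq\phi^1_\Lambda$. The measures $\phi^0$ and $\phi^1$ are invariant under the automorphisms of $\Z^d$ and are mixing. In particular,
\[
\kappa(r):=\sup\big\{\Cov_{\phi^1}(\omega_e,\omega_f):\operatorname{dist}(e,f)\ge r\big\}\underset{r\to+\infty}{\longrightarrow}0.
\]

\textit{Assume for a contradiction that $\phi^0\ne\phi^1$.} Two ordered measures with the same marginals are equal, so
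\[
\Delta:=\phi^1[\omega_e]-\phi^0[\omega_e]>0.
\]
For a finite set of edges $F$, let $\rho(F)=\phi^1[F\text{ closed}]/\phi^0[F\text{ closed}]$, and define $\rho_\Lambda(F)$ in the same way with $\phi^1_\Lambda$ and $\phi^0_\Lambda$. Then $\rho_\Lambda(F)\le\rho(F)\le 1$ and $\rho_\Lambda(F)\to\rho(F)$ as $\Lambda\uparrow\Z^d$. By \eqref{eq:ratio}, $\rho$ is non-increasing in $F$. Let
\[
\pi(r)=\sup\big\{\rho(\gamma):\gamma\text{ is a path whose endpoints are at distance at least }r\big\}.
\]
Finally, let $c_0=(1-p)^{2d}/2$. In a box, the number $\alpha$ of Lemma~\ref{lem:cov} is at least $c_0$ as soon as $h_x\le1/2$ and all the edges of the box have parameter at most $p$.

\begin{lemma}\label{lem:pi}
There exists $c>0$ such that, for every integer $r\ge1$,
\[
\pi(r)\ge c\,r^{1-d}\qquad\text{and}\qquad\kappa(r)\le2\pi(r)/c_0.
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be a box and $h=\one_{\partial\Lambda}$. By Lemma~\ref{lem:K}(c), $K^h(x,u)\le\pi(\|x-u\|_\infty)$. The second inequality follows from Lemma~\ref{lem:cov}(b) by letting $\Lambda\uparrow\Z^d$. For the first one, take $\Lambda=\{-r,\dots,r\}^d$. By Lemma~\ref{lem:cov}(a) applied to the fields $0$ and $h$, and by Lemma~\ref{lem:K}(a), we have $c_0\Delta\le m^h(0)\le|\partial\Lambda|\,\pi(r)$.
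\end{proof}

The following lemma bounds $\rho$ by an arbitrary power of a variance.

\begin{lemma}\label{lem:boost}
For every integer $k\ge1$, there exists $C_k$ such that the following holds. Let $F=\{e_1,\dots,e_n\}$ be a set of $n\ge1$ edges with no common endpoint, let $U=\frac1n\sum_i(1-\omega_{e_i})$, and let $v=\Var_{\phi^1}(U)+1/n$. Then $\rho(F)\le C_kv^k$.
\end{lemma}

\begin{proof}
Let $\delta=\Delta/(8k)$ and $M=4/(c_0\delta^2)$. Since $\rho\le1$, we may assume that $v$ is so small that $n\ge2M$ and $e^{2M}v\le\delta^2$. Let $Y=U-\phi^1[U]$. Take a box $\Lambda$ so large that the set $X$ of the $2n$ endpoints of $F$ lies in $\Lambda\setminus\partial\Lambda$ and that $\phi^1_\Lambda[Y^2]\le v$.

\smallskip

\textit{Adding a field.} Let $h$ be equal to $1$ on $\partial\Lambda$, to $M/n$ on $X$, and to $0$ elsewhere. Let $\mu$ be the law of the edges of $\Lambda$ under $\phi^h_\Lambda$. Summing over the states of the edges between $X$ and $\gh$ multiplies the weight of each configuration by a factor between $1$ and $(1+(q-1)M/n)^{2n}\le e^{2M}$. Hence
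\begin{equation}\label{eq:density}
e^{-2M}\le\frac{d\mu}{d\phi^1_\Lambda}\le e^{2M},\qquad\text{and so}\qquad\mu[Y^2]\le e^{2M}v\le\delta^2.
\end{equation}
For $s\ge0$, let $\mu_s$ be the probability measure proportional to $e^{sY}\mu$. It is again a random-cluster measure with field $h$, in which the parameters of $e_1,\dots,e_n$ have been lowered. For this measure, Lemma~\ref{lem:K}(a) gives $\sum_{u\in X}K^h(x,u)\le n/M$ for every $x$. So, by Lemma~\ref{lem:cov}(b),
\begin{equation}\label{eq:var}
\forall s\ge0,\quad\Var_{\mu_s}(Y)\le\frac1{4n}+\frac1{c_0M}\le\frac{\delta^2}2.
\end{equation}

\textit{Tilting.} Let $L(s)=\log\mu[e^{sY}]$. The function $L'(s)=\mu_s[Y]$ is continuous and non-decreasing. It satisfies $|L'(0)|\le\delta$, and it tends to $1-\phi^1[U]\ge\Delta>2\delta$ as $s\to+\infty$. So there is $s_*>0$ such that $L'(s_*)=2\delta$, and then
\[
-\delta s_*\le L(s_*)\le2\delta s_*.
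\]
By \eqref{eq:var}, \eqref{eq:density} and Chebyshev's inequality,
\begin{equation}\label{eq:sstar}
\frac12\le\mu_{s_*}[\delta\le Y\le3\delta]\le e^{3\delta s_*-L(s_*)}\mu[Y\ge\delta]\le e^{4\delta s_*}\,\frac{e^{2M}v}{\delta^2}.
\end{equation}

\textit{Comparing with the free measure.} The ratio $\phi^1_\Lambda[e^{sY}]/\phi^0_\Lambda[e^{sY}]$ converges to $\rho_\Lambda(F)$ as $s\to+\infty$. It is non-increasing in $s$. Indeed, its logarithmic derivative is the mean of the decreasing function $Y$ under a wired measure, minus its mean under the free measure with the same edge parameters. Moreover, $\phi^0_\Lambda[e^{sY}]\ge e^{s\Delta}$ by Jensen's inequality. Since $\Delta-2\delta\ge4k\delta$, we obtain
\[
\rho_\Lambda(F)\le\frac{\phi^1_\Lambda[e^{s_*Y}]}{\phi^0_\Lambda[e^{s_*Y}]}\overset{\eqref{eq:density}}{\le}e^{2M+L(s_*)-\Delta s_*}\le e^{2M-4k\delta s_*}\overset{\eqref{eq:sstar}}{\le}e^{2M}\Big(\frac{2e^{2M}v}{\delta^2}\Big)^k.
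\]
It remains to let $\Lambda\uparrow\Z^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $n,r\ge1$ be integers, and let $\gamma$ be a path whose endpoints are at distance at least $2nr$. For each $i\in\{0,\dots,n-1\}$, choose an edge of $\gamma$ that joins the spheres of radii $i(r+1)$ and $i(r+1)+1$ around the first vertex of $\gamma$. These $n$ edges are at mutual distances at least $r$, so they satisfy $v\le\kappa(r)+2/n$. Lemma~\ref{lem:boost} with $k=d+2$ gives
\[
\pi(2nr)\le C_{d+2}\big(\kappa(r)+2/n\big)^{d+2}.
\]
A first consequence is that $\pi(r)\to0$. Next, we take $n=\lceil1/\pi(r)\rceil$ and use the second inequality of Lemma~\ref{lem:pi}. If $r_0=1$ and $r_{j+1}=2r_j\lceil1/\pi(r_j)\rceil\le4r_j/\pi(r_j)$, we get $\pi(r_{j+1})\le C\pi(r_j)^{d+2}$ for some constant $C$. Therefore,
\[
r_{j+1}^d\,\pi(r_{j+1})\le4^dC\,\pi(r_j)\times r_j^d\,\pi(r_j).
\]
Since $\pi(r_j)\to0$, it follows that $r_j^d\pi(r_j)\to0$. This contradicts the first inequality of Lemma~\ref{lem:pi}.
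\end{proof}

\section{Proof of Theorem \ref{thm:high}}\label{sec:high}

By Theorem~\ref{thm:main}(i), it is enough to study the free measure. We prove a triangle condition in the sense of \cite{AN84}. The idea of avoiding the lace expansion by comparing the two-point function with the Green function of an effective random walk is taken from Duminil-Copin, Markar, Panis and Slade \cite{DMPS26}. The argument below is self-contained.

We use the parameter $\lambda=2d\beta$, and we let $J(x,y)=\frac1{2d}\one_{x\sim y}$ and $\tau_\lambda(x,y)=\phi^0[x\lr y]$. Products of kernels are matrix products. All our kernels are symmetric and translation invariant, so they commute. Let
\[
B_\lambda=J\tau_\lambda,\qquad\sigma_\lambda=I+\lambda B_\lambda,\qquad\nabla(\lambda)=(J\sigma_\lambda^3)(0,0).
\]
Recall that $\tau_\lambda$ is the increasing limit of the two-point functions $\tau_\Lambda$ of the measures $\phi^0_\Lambda$ \cite[Chapter~5]{Gri06}. So \eqref{eq:sprinkle} gives, for $\lambda\le\lambda'$,
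\begin{equation}\label{eq:dyson}
\tau_{\lambda'}\le\tau_\lambda+(\lambda'-\lambda)\tau_\lambda J\tau_{\lambda'}\qquad\text{and}\qquad B_{\lambda'}\le B_\lambda+(\lambda'-\lambda)B_\lambda B_{\lambda'}.
\end{equation}
In particular, $\tau_\lambda\le\sigma_\lambda$, and $\lambda\mapsto\tau_\lambda(0,\cdot)$ is locally Lipschitz from $[0,\lambda_c)$ to $\ell^1(\Z^d)$. Thus $\chi$ and $\nabla$ are locally Lipschitz on $[0,\lambda_c)$, with $\chi(0)=1$ and $\nabla(0)=0$.

\begin{lemma}\label{lem:AN}
For almost every $\lambda<\lambda_c$, we have $\chi'(\lambda)\ge(1-\nabla(\lambda))\chi(\lambda)^2$.
\end{lemma}

\begin{proof}
We drop $\lambda$ from the notation. Let $\Lambda$ be a box, and let $\tau^S_\Lambda(v,y)=\one_{v\notin S}\,\tau_{\Lambda-E(S)}(v,y)$. We have
\begin{equation}\label{eq:deplete}
\tau_\Lambda(v,y)-\tau^S_\Lambda(v,y)\le\sum_{w\in S}\sigma(v,w)\tau(w,y).
\end{equation}
This is clear if $v\in S$, and otherwise it follows from Theorem~\ref{thm:SL} with $F=E(S)$. By conditioning on $\calC_w$, we deduce the tree-graph inequality
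\begin{equation}\label{eq:tree}
\phi^0_\Lambda[u,w\in\calC_0]=\phi^0_\Lambda\big[\tau_\Lambda(u,0)-\tau_\Lambda^{\calC_w}(u,0)\big]\le\sum_z\tau(w,z)\sigma(u,z)\tau(z,0).
\end{equation}

Increasing $\beta$ on an edge $\{u,v\}$ amounts to adding a parallel edge. So the derivative of $\tau_\Lambda(0,y)$ in the parameter $\beta$ of this edge equals
\[
\phi^0_\Lambda[0\lr u,\ v\lr y,\ u\nlr v]+\phi^0_\Lambda[0\lr v,\ u\lr y,\ u\nlr v]+(q-1)\Cov_{\phi^0_\Lambda}(\one_{0\lr y},\one_{u\lr v}).
\]
The covariance is non-negative. By conditioning on $\calC_0$ and using \eqref{eq:deplete} and \eqref{eq:tree}, we obtain
\begin{align*}
\frac d{d\lambda}\sum_{y\in\Lambda}\tau_\Lambda(0,y)&\ge\sum_{u,v,y\in\Lambda}J(u,v)\,\phi^0_\Lambda\big[\one_{u\in\calC_0}\tau^{\calC_0}_\Lambda(v,y)\big]\\
&\ge\sum_{u,v,y\in\Lambda}\tau_\Lambda(0,u)J(u,v)\tau_\Lambda(v,y)-\chi^2\,(J\sigma^2\tau)(0,0).
\end{align*}
The last term is at most $\chi^2\nabla$. We integrate over an interval of $[0,\lambda_c)$ and let $\Lambda\uparrow\Z^d$.
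\end{proof}

We also need a return probability estimate with a constant that does not depend on the dimension. Its proof is a variant of Hal\'asz's level set argument \cite{Hal77}.

\begin{lemma}\label{lem:return}
There exists a universal constant $C_*\ge2$ such that the following holds for $d\ge2^{11}$. If $Q$ is a symmetric and translation invariant Markov kernel on $\Z^d$ and $P=JQ$, then
\[
\forall n\ge4,\quad P^n(0,0)\le C_*n^{-5}P^4(0,0).
\]
\end{lemma}

\begin{proof}
We work on the dual torus, with normalized Lebesgue measure $|\cdot|$. The Fourier transform $\hat P$ is real. Let
\[
\psi(k)=1-\hat P(k)^2=\sum_xP^2(0,x)\big(1-\cos(k\cdot x)\big)\qquad\text{and}\qquad A_s=\{\psi\le s\}.
\]
Since $\psi(2k)\le4\psi(k)$, the doubling map sends $A_s$ into $A_{4s}$. Let $s\le1/2$, so that $\hat J^2\ge1/2$ on $A_s$. On the $2^d$ preimages of a point $2k$, the function $\hat J$ takes the values $\frac1d\sum_i\pm\cos k_i$. By Chebyshev's inequality, the proportion of these preimages that belong to $A_s$ is at most $2/d\le4^{-5}$. Hence $|A_s|\le4^{-5}|A_{4s}|$. By iterating until the level lies in $(1/8,1/2]$, we get
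\[
|A_s|\le(8s)^5|A_{1/2}|\le4\,(8s)^5P^4(0,0).
\]
We now split $P^n(0,0)\le\int(1-\psi)^{n/2}$ according to whether $\psi>1/2$ or not:
\[
P^n(0,0)\le2^{-(n-4)/2}P^4(0,0)+\int_0^{+\infty}\frac n2\,e^{-ns/2}\,4\,(8s)^5P^4(0,0)\,ds.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let $d\ge2^{11}$, $R=C_*^2$ and $\varepsilon=1/(2R)$. Assume that $\nabla\le\varepsilon$ on $[0,\lambda_*]$ for some $\lambda_*<\lambda_c$. We will show that $\nabla(\lambda_*)\le C/d$ for a universal constant $C$. By Lemma~\ref{lem:AN},
\begin{equation}\label{eq:chi}
\forall\lambda\le\lambda'\le\lambda_*,\quad(1-\varepsilon)(\lambda'-\lambda)\le\frac1{\chi(\lambda)}-\frac1{\chi(\lambda')}.
\end{equation}
In particular, $\lambda_*\le2$.

Consider the Markov kernels $P_\lambda=B_\lambda/\chi(\lambda)$. Let $\lambda\le\lambda'\le\lambda_*$ be such that $r:=\chi(\lambda')/\chi(\lambda)\le R$. By \eqref{eq:chi}, $(\lambda'-\lambda)\chi(\lambda)<1$. We can thus iterate the second inequality of \eqref{eq:dyson}, which gives $P_{\lambda'}\le r^{-1}\sum_{n\ge1}P_\lambda^n$. By Lemma~\ref{lem:return},
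\[
P_{\lambda'}^4(0,0)\le r^{-4}\sum_{n\ge4}n^3P^n_\lambda(0,0)\le C_*r^{-4}P^4_\lambda(0,0).
\]
We apply this successively between the parameters at which $\chi$ equals $1,R,R^2,\dots$, with a last step where $r\le R$. Since $C_*R^{-4}=R^{-7/2}$ and $P_0=J$, we obtain
\[
\forall\lambda\le\lambda_*,\quad P^4_\lambda(0,0)\le\frac{C_*}d\,\chi(\lambda)^{-7/2}.
\]

Let $b_j(\lambda)=\sup_xB^j_\lambda(0,x)$. The Fourier transform of $P_\lambda^4$ is non-negative, so $b_4(\lambda)=\chi(\lambda)^4P_\lambda^4(0,0)\le C_*\chi(\lambda)^{1/2}/d$. Since $\chi'\ge\chi^2/2$,
\[
\int_0^{\lambda_*}b_4\,d\lambda\le\frac{2C_*}d\int_1^{+\infty}z^{-3/2}\,dz=\frac{4C_*}d.
\]
By \eqref{eq:dyson}, $b_j(\lambda')-b_j(\lambda)\le j(\lambda'-\lambda)b_{j+1}(\lambda')$, and so
\[
b_j(\lambda_*)\le\frac1{2d}+j\int_0^{\lambda_*}b_{j+1}\,d\lambda.
\]
Taking $j=3,2,1$ in turn shows that $b_3,b_2,b_1$ are bounded by a universal multiple of $1/d$ at $\lambda_*$. Since $J(0,0)=0$, we have $\nabla\le3\lambda b_1+3\lambda^2b_2+\lambda^3b_3$. So $\nabla(\lambda_*)\le C/d$, as claimed.

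Choose $d_0\ge2^{11}$ such that $C/d_0<\varepsilon$, and let $d\ge d_0$. By continuity of $\nabla$, all the above bounds hold on $[0,\lambda_c)$. Letting $\lambda'\uparrow\lambda_c$ in \eqref{eq:chi} gives the upper bound on $\chi$. Moreover, $\sum_{x\ne0}\tau_\lambda(0,x)^2\le\lambda^2b_2(\lambda)$ is bounded on $[0,\lambda_c)$. As a supremum of continuous non-decreasing functions, $\tau_\lambda(0,x)$ is left-continuous in $\lambda$. So $\tau_{\lambda_c}(0,\cdot)$ is square-summable.

Under $\phi^0_{p_c}$ there is at most one infinite cluster \cite[Chapter~4]{Gri06}, so the FKG inequality gives $\phi^0_{p_c}[|\calC_0|=+\infty]^2\le\inf_x\tau_{\lambda_c}(0,x)=0$. We conclude by Theorem~\ref{thm:main}(i).
\end{proof}

\section{Some perspectives}\label{sec:persp}

\paragraph{A. Percolation at criticality in low dimensions.} By Theorem~\ref{thm:main}(i), for every $d$ and $q\in[1,2]$, the absence of a critical infinite cluster under the wired measure is equivalent to $\inf_x\phi^0_{p_c}[0\lr x]=0$. For $q=2$ and $d\ge3$, the latter follows from the infrared bound, but reflection positivity is not available for non-integer $q$. To follow the strategy of \cite{KN24} instead, one would like to compare connections to the boundary under the two boundary conditions. For $q<2$, is there a constant $C_q$ such that $\phi^1_\Lambda[x\lr\partial\Lambda]\le C_q\,\phi^0_\Lambda[x\lr\partial\Lambda]$ on every graph?

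\paragraph{B. A GHS inequality.} Lemma~\ref{lem:K} implies that $s\mapsto m^{sh}(x)/s$ is non-increasing. This is a weak form of concavity of the magnetization in the field. Does the GHS inequality itself hold for all $q\in[1,2]$?

\end{document}
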